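\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem*{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}

\title[Short exponential sums with poles of arbitrary order]
{Short exponential sums with poles of arbitrary order in the optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

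\begin{document}

\begin{abstract}
Let $g(n)=\sum_{|j|\le k}a_jn^j$ be a Laurent polynomial modulo a prime $q$
with a pole at the origin. For every fixed $k$ we prove that
\[
\sum_{n\le N}e^{2\pi i g(n)/q}=o(N)
\]
uniformly in $g$ if and only if $\log N/\log\log q\to\infty$. The upper bound
allows multiplicative coefficients and composite moduli. Its real analogue gives
the joint equidistribution of $x/n,\dots,x/n^k$ far beyond the
Vinogradov--Korobov range. We also obtain Gowers uniformity of all orders on
almost all short intervals, and cancellation in two-variable sums with several
poles over arbitrary rectangles with sides at least a large power of $\log q$.
\end{abstract}

\maketitle

\section{Introduction}

Write $e(t)=e^{2\pi it}$ and $e_q(t)=e(t/q)$. A \emph{Laurent polynomial of
degree at most $k$ modulo $q$} is an expression
\[
g(n)=\sum_{j=-k}^{k}a_jn^j,\qquad a_j\in\Z/q\Z,
\]
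in which $n^{-1}$ means the inverse $\bar n$ of $n$ modulo $q$. We put
$e_q(g(n))=0$ when $\gcd(n,q)>1$. We call $g$ \emph{polar} if
$\gcd(a_{-d},q)=1$ for some $1\le d\le k$.

The basic question about incomplete sums with these phases is the following.

\begin{problem}
Fix $k\ge1$ and let $q$ be a large prime. How large must $N\le q$ be in order that
\begin{equation}\label{eq:problem}
\sum_{n\le N}e_q(g(n))=o(N)
\end{equation}
uniformly over polar Laurent polynomials $g$ of degree at most $k$?
\end{problem}

Weil's bound gives \eqref{eq:problem} when $N/(\sqrt q\log q)\to\infty$. For
$k=1$, the case of Kloosterman sums, much shorter sums became accessible through
the method of Karatsuba \cite{Ka95}, developed by Korolev \cite{Ko00}. Bourgain
and Garaev \cite{BG14} proved
\[
\max_{\gcd(a,q)=1}\Bigl|\sum_{n\le N}e_q(a\bar n)\Bigr|
\ll N\,\frac{(\log q)(\log\log q)^3}{(\log N)^{3/2}},
\]
and the estimates recorded by Korolev in \cite{Ko16} give cancellation once
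$\log N$ is large compared with $(\log q)^{2/3}(\log\log q)^{1/3}$. For higher
powers of $\bar n$, see \cite{C04} and \cite[Corollary 1.7]{FKMRRS17}. We have
found no estimate in the literature, for any $k$, that gives \eqref{eq:problem}
below $N=\exp((\log q)^{2/3})$. In the other direction, Garaev and Shparlinski
\cite{GS23} showed that \eqref{eq:problem} can fail for $k=1$ and
$N\asymp(\log q)^A$, for each fixed $A>1$.

We close this gap for poles of every order.

\begin{theorem}\label{thm:mod}
Let $k\ge1$.
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$ there is $A=A(k,\varepsilon)$ with the
following property. Let $q\ge A$ be an integer and let $(\log q)^A\le N\le q$.
Then
\[
\Bigl|\sum_{n\le N}f(n)e_q(g(n))\Bigr|\le\varepsilon N
\]
for every polar Laurent polynomial $g$ of degree at most $k$ modulo $q$ and every
multiplicative function $f$ with $|f|\le1$.
\item[(ii)] For every $A\ge1$, every sufficiently large prime $q$ and every
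$1\le N\le(\log q)^A$,
\[
\max_{\gcd(a,q)=1}\Bigl|\sum_{n\le N}e_q(a\bar n^k)\Bigr|\gg_A N.
\]
\end{enumerate}
\end{theorem}

Thus \eqref{eq:problem} holds exactly when $\log N/\log\log q\to\infty$. Part
(ii) is an elementary variant of the lower bound of \cite{GS23}; the substance of
the theorem is part (i).

The exponent $2/3$ also occurs for the real phases $x/n^j$, where the method of
Vinogradov and Korobov requires $\log N\gg(\log x)^{2/3}$; see \cite{W63}. The
phases $x_1/n+x_2/n^j$ are treated at prime arguments in
\cite[Section 1.3]{MRSTT22}, where it is suggested on heuristic grounds that
coefficients as large as $\exp(N^c)$ should be permissible. For sums over all
integers we prove the following.

\begin{theorem}\label{thm:real}
For $k\ge1$ and $\varepsilon>0$ there is $A=A(k,\varepsilon)$ with the following
property. Let $x_1,\dots,x_k\in\R$, and suppose that for some $1\le d\le k$ the
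number $W=|x_d|/N^d$ satisfies
\[
W\ge A,\qquad N\ge(\log W)^A.
\]
Then, for every real polynomial $P$ of degree at most $k$ and every multiplicative
function $f$ with $|f|\le1$,
\[
\Bigl|\sum_{n\le N}f(n)\,e\Bigl(\frac{x_1}{n}+\dots+\frac{x_k}{n^k}+P(n)\Bigr)\Bigr|
\le\varepsilon N.
\]
\end{theorem}

No condition is imposed on the other coefficients. By Weyl's criterion, the points
\[
\bigl(x/n,\;x/n^2,\;\dots,\;x/n^k\bigr),\qquad n\le N,
\]
become equidistributed modulo one whenever $x/N^k\to\infty$ and
$\log N/\log\log x\to\infty$. For an integer $x$, this says that its last $k$
digits in a random base $n\le N$, each divided by $n$, are asymptotically
independent and uniform.

Fouvry, Kowalski and Michel \cite{FKM13} determined when trace functions, such as
$e_q(g(n))$, are Gowers uniform over a full period. Our last theorem treats short
intervals inside an initial segment, which may itself be of polylogarithmic length.

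\begin{theorem}\label{thm:gowers}
For $k,r\ge1$ and $\varepsilon>0$ there is $A=A(k,r,\varepsilon)$ such that the
following hold for every prime $q\ge A$ and all Laurent polynomials
$g,g_0,\dots,g_r$ of degree at most $k$ modulo $q$.
\begin{enumerate}
\item[(i)] If $g$ is polar and $X\ge H\ge(\log q)^A$, then
\[
\frac1X\sum_{y\le X}\bigl\|e_q(g(y+\cdot))\bigr\|_{U^r[H]}\le\varepsilon.
\]
\item[(ii)] If some $g_i$ is polar and $\min(M,N)\ge(\log q)^A$, then
\[
\Bigl|\frac1{MN}\sum_{m\le M}\sum_{n\le N}\prod_{j=0}^r e_q\bigl(g_j(m+jn)\bigr)\Bigr|
\le\varepsilon.
\]
\end{enumerate}
\end{theorem}

Our constants $A$ grow very quickly with $1/\varepsilon$. The theorems therefore
extend the range of cancellation, and do not improve the known savings for longer
sums. They make no assertion about sums over primes.

The proof begins by extracting a divisor of $n$ with the Tur\'an--Kubilius
inequality, as in \cite{Ka86,BSZ13}; we use the formulation of Bergelson and
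Richter \cite{BR22}. Its central step is a counting form of the fact that the
mutual informations between one random variable and several independent ones sum
to at most the entropy of the first. Inequalities of this kind underlie Tao's
entropy decrement argument \cite{T16}; see also \cite{TT18} and
\cite[Section 3]{HLO26}. There the independent variables are residues modulo
primes, while here they are the prime factors themselves. The passage from
non-concentration at a fine scale to equidistribution at a coarse scale is in the
spirit of \cite{BLMV09}. The restriction of short intervals to multiples, used for
Theorem \ref{thm:gowers}, follows \cite{MRT20}.

We use the following notation. Put $[N]=\{1,\dots,N\}$ and $\T=\R/\Z$, and let
$\|t\|$ be the distance from $t$ to the nearest integer. The lengths $N,M,H,X$
are integers. The symbol $\E$ denotes an expectation, or an average when it is
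indexed by a finite set. For a finite nonempty set $\cP$ of primes, put
\[
S(\cP)=\sum_{p\in\cP}\frac1p .
\]
A \emph{random prime from $\cP$} takes the value $p$ with probability
$1/(pS(\cP))$. By Mertens' theorem, if $\cP$ consists of the primes in
$(x,x^b]$ with $b>1$ fixed, then $S(\cP)\to\log b$ as $x\to\infty$.

Here is an outline of the proof for the model phase $x/n^k$.

\medskip
\noindent\textbf{Step 1: Removing a prime factor.}
Put $\theta(n)=x/n^k\bmod 1$. Then $\theta(n)=p^k\theta(pn)$. The only arithmetic
input is that $\theta(pn)$ can be very close to a rational with small denominator
for few primes $p$. This holds because a nonzero integer $z$ has $O(\log|z|)$
prime factors, and it is the source of the polylogarithmic threshold.

\medskip
\noindent\textbf{Step 2: Non-concentration.}
Take independent primes $p_0,\dots,p_K$ of size roughly $Q$. The first
$O(\log Q)$ digits of $\theta(p_0\cdots p_K)$, together with $p_i$, nearly
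determine the value of $\theta$ at the product with $p_i$ removed. By Weyl's
inequality, placing that value in a set of measure $Q^{-2\sigma}$ confines $p_i$
to a set of probability $Q^{-\sigma}$. The digits can do this for only
$O(1/\sigma)$ indices $i$. Hence, for large $K$, the point
$\theta(p_1\cdots p_K)$ rarely lies in such a set.

\medskip
\noindent\textbf{Step 3: Choosing a divisor.}
A typical integer has, at some scale, $K$ prime factors whose logarithms are
nearly equal. We construct a measure on divisors $c=uv\ell p_1\cdots p_K$ whose
multiples cover the integers almost evenly. The primes $u,v$ are bounded by a
power of $\log Q$, and $\ell$ is a small power of $Q$.

\medskip
\noindent\textbf{Step 4: Cancellation.}
Let $u,v$ range over small sets of primes with total product $L$. The average
over $u,v$ is then a trigonometric polynomial in $\theta(Ln)$. By the Chinese
remainder theorem it is small outside a set of measure $L^{-\sigma'}$, for some
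$\sigma'>0$, and Step 2 applies to this set. The prime $\ell$ absorbs the sharp
cutoff at $N$, so that the primes $p_i$ remain independent.

\medskip
\noindent\textbf{Step 5: Completion.}
The resulting bound for the sum over $c$ is uniform in the cofactor. This gives
the upper bounds in Theorems \ref{thm:mod} and \ref{thm:real}. Applied to finite
differences of the phase, it gives Theorem \ref{thm:gowers}.

\section{Preliminaries on characters, polynomial orbits and Gowers norms}

\subsection{Characters of the rationals}
A \emph{character} will mean an additive homomorphism $\chi:\Q\to\T$. We need two
families. The first is $\xi\mapsto x\xi\bmod1$, for $x\in\R$.

For the second, decompose $\Q/\Z$ into its primary components, and let $\pi_q$ be
the projection onto the sum of the components belonging to primes dividing $q$.
For $a\in\Z$ put
\[
\chi_{a,q}(\xi)=\pi_q(a\xi/q).
\]
If $\gcd(n,q)=1$, multiplication by $n$ is invertible on the image of $\pi_q$.
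Since $n^j\chi_{a,q}(n^{-j})=a/q$, it follows that
\begin{equation}\label{eq:modchar}
\chi_{a,q}(n^{-j})=a\bar n^j/q\pmod 1 .
\end{equation}

\begin{defn}\label{def:dispersed}
A character $\chi$ is \emph{$(d,T,D)$-dispersed} if, for all integers
$1\le s,t\le T$ and all real $y$ with $|y|\le T$, at most $D$ primes $p$ satisfy
\begin{equation}\label{eq:dispersed}
\chi\Bigl(\frac{s}{(tp)^d}\Bigr)=\frac{y}{p^d}\pmod1 .
\end{equation}
A phase
\begin{equation}\label{eq:phase}
\phi(n)=\sum_{j=1}^k\chi_j(n^{-j})+P(n),
\end{equation}
where the $\chi_j$ are characters and $P$ is a real polynomial of degree at most
$k$, is \emph{$(T,D)$-admissible} if $\chi_d$ is $(d,T,D)$-dispersed for some
$d\in[k]$.
\end{defn}

\begin{lem}\label{lem:dispersed}
Let $d\in[k]$ and $T\ge2$.
\begin{enumerate}
\item[(i)] If $|x|\ge2T^{k+1}$, then $\xi\mapsto x\xi$ is
$(d,T,3\log|x|)$-dispersed.
\item[(ii)] If $q>T$ and $\gcd(a,q)=1$, then $\chi_{a,q}$ is
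$(d,T,2(k+3)\log q)$-dispersed.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Equation \eqref{eq:dispersed} says that $xs/t^d-y$ is an integer divisible by
$p^d$. This number does not depend on $p$. It is nonzero because
$|x|s/t^d\ge2T>|y|$, and its absolute value is at most $2|x|T\le x^2$. So it has
at most $3\log|x|$ prime factors.

(ii) Suppose that \eqref{eq:dispersed} holds for a prime $p\nmid q$.
Multiplication by $qt^d$ turns its left side into $\pi_q(as/p^d)=0$. Hence
$z=qt^dy$ is an integer divisible by $p^d$. Multiplication by $(tp)^d$ gives
$t^dy=as/q\pmod1$. As $1\le s<q$, this shows that $z\ne0$. Thus either every
solution $p$ divides $q$, or every solution divides the nonzero integer $qz$,
which does not depend on $p$ and satisfies $|qz|\le q^{k+3}$.
\end{proof}

\subsection{Polynomial orbits and thin sets}
For a positive integer $n$ and $z\in\T^k$, write
\[
n\cdot z=(nz_1,n^2z_2,\dots,n^kz_k).
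\]
We use Weyl's inequality in the following standard form; see
\cite[Proposition 4.3]{GT12}. There is a positive integer $C_k$ such that, if
$0<\rho<1/2$ and
\[
\bigl|\E_{n\in[H]}e(\alpha_1n+\dots+\alpha_kn^k)\bigr|\ge\rho,
\]
then some integer $1\le s\le\rho^{-C_k}$ satisfies
$\|s\alpha_j\|\le\rho^{-C_k}H^{-j}$ for all $j\in[k]$. Throughout the paper,
\[
\gamma=\frac1{4(C_k(k+1)+1)} .
\]

Let $R\ge2$ be an integer, put $Q=R^{1/\gamma}$, and fix $d\in[k]$. An
\emph{$R$-set} is a subset of $\T^k$ that is a union of grid cubes
$\prod_j[i_j/R,(i_j+1)/R)$ with $i_j\in\Z$. Its \emph{width} is the largest
Lebesgue measure of its intersection with a circle parallel to the $d$th
coordinate axis. A point $z\in\T^k$ is \emph{minor} if
\[
\|sz_d\|>Q^{1/4-d}\qquad\text{for all integers }1\le s\le Q^{1/4}.
\]

\begin{lem}\label{lem:orbit}
Let $E$ be an $R$-set of width at most $\rho$, let $z$ be minor, and let
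$H\ge Q$. Then
\[
\#\{n\in[H]:n\cdot z\in E\}\ll_k(\rho+R^{-1})H .
\]
\end{lem}

\begin{proof}
Let $\Phi(t)=|\E_{h\in[R]}e(ht)|^2$. This function has integral $1/R$, it is at
least $4/\pi^2$ when $\|t\|\le1/(2R)$, and its translates by the $R$ multiples of
$1/R$ sum to $1$. Put
\[
\Psi(\theta)=\sum_{\xi}\prod_{j=1}^k\Phi(\theta_j-\xi_j),
\]
where $\xi$ runs over the centres of the cubes of $E$. Then $0\le\Psi\le1$, and
$\Psi\ge(4/\pi^2)^k$ on $E$. At most $\rho R$ centres have given coordinates
$(\xi_j)_{j\ne d}$, so $\int\Psi\,d\theta_d\le\rho$ everywhere.

The difference $\Psi-\int\Psi\,d\theta_d$ is a sum of at most $(2R)^k$ terms
$\widehat\Psi(h)e(h_1\theta_1+\dots+h_k\theta_k)$, with $0<|h_d|<R$ and
$|\widehat\Psi(h)|\le1$. For each of them,
\[
\Bigl|\E_{n\in[H]}e\Bigl(\sum_jh_jz_jn^j\Bigr)\Bigr|<R^{-k-1}.
\]
Indeed, otherwise Weyl's inequality gives $s'\ge1$ with
$s'|h_d|\le R^{C_k(k+1)+1}=Q^{1/4}$ and $\|s'h_dz_d\|\le Q^{1/4-d}$, although $z$
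is minor. Therefore $\E_{n\in[H]}\Psi(n\cdot z)\le\rho+2^k/R$.
\end{proof}

\subsection{Gowers norms}\label{sec:gowers}
This subsection is needed only for Theorem \ref{thm:gowers}. The number
$\|F\|_{U^r[H]}^{2^r}$ is the average of
\[
\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}F(h_\omega),\qquad
h_\omega=h_0+\omega_1h_1+\dots+\omega_rh_r,
\]
over the integer tuples $(h_0,\dots,h_r)$ with all $h_\omega\in[H]$. Here
$\mathcal C$ is complex conjugation. One has
$\|F\|_{U^r[H]}\ll_r\|F\|_{U^{r+1}[H]}$. We quote three results, for functions
bounded by $1$.

\begin{enumerate}
\item[(G1)] \emph{The inverse theorem} \cite[Theorem 1.3]{GTZ12}. Given $r\ge2$
and $\varepsilon>0$, there are $c_1,C>0$ and a finite list of $(r-1)$-step
nilmanifolds $G/\Gamma$, with Riemannian metrics, as follows. Let $\mathcal N$ be
the class of sequences $\psi(h)=\Theta(b^h\xi)$, where $G/\Gamma$ is in the list,
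$b\in G$, $\xi\in G/\Gamma$, and $\Theta$ is $C$-Lipschitz with $|\Theta|\le1$.
If $\|F\|_{U^r[H]}\ge\varepsilon$, then
$|\E_{h\in[H]}F(h)\overline{\psi(h)}|\ge c_1$ for some $\psi\in\mathcal N$.
\item[(G2)] \emph{Its converse} \cite[Corollary 11.6]{GT10}. If
$|\E_{h\in[H]}F(h)\overline{\psi(h)}|\ge\rho>0$ for some $\psi\in\mathcal N$,
then $\|F\|_{U^r[H]}\gg_{\rho,\mathcal N}1$.
\item[(G3)] \emph{The generalized von Neumann theorem}
\cite[Proposition 7.1]{GT10}. Given $r\ge1$ and $\varepsilon>0$, there is
$\varepsilon'>0$ such that, if $H\ge1/\varepsilon'$ and
$\|F_i\|_{U^{r+1}[(r+1)H]}\le\varepsilon'$ for some $i$, then
$|\E_{m,n\in[H]}\prod_{j=0}^rF_j(m+jn)|\le\varepsilon$.
\end{enumerate}
The class $\mathcal N$ is preserved by the substitutions $h\mapsto ch+h'$ with
$c,h'\in\Z$.

\section{A non-concentration estimate for products of many primes}

Let $\chi_1,\dots,\chi_k$ be characters and let $L$ be a positive integer. Define
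\begin{equation}\label{eq:theta}
\theta(n)=\bigl(\chi_j((Ln)^{-j})\bigr)_{j=1}^k\in\T^k .
\end{equation}
By additivity,
\begin{equation}\label{eq:remove}
m\cdot\theta(mn)=\theta(n)\qquad(m,n\ge1).
\end{equation}

\begin{prop}\label{prop:budget}
Fix $0<\sigma\le\gamma/2$, $0<\eta\le1/(20k)$ and an integer $K\ge1$, and put
$K_0=\lceil4k^2/\sigma\rceil$. Let $R$ be a large integer and $Q=R^{1/\gamma}$.
Suppose that $\chi_d$ is $(d,T,Q^{1/4})$-dispersed, where $T\ge LQ^{K(1+\eta)}$.
Let $p_1,\dots,p_K$ be independent random primes from the set $\cP$ of primes in
$(Q,Q^{1+\eta}]$. Then every $R$-set $E$ of width at most $Q^{-2\sigma}$ satisfies
\[
\PP\bigl(\theta(p_1\cdots p_K)\in E\bigr)\le\frac{K_0}{K+1}+o(1)
\]
as $Q\to\infty$, uniformly in $E$, $L$, $T$ and the characters.
\end{prop}

\begin{proof}
Take one more independent random prime $p_0$ from $\cP$, and put
\[
Z=\theta(p_0p_1\cdots p_K),\qquad I=\#\{0\le i\le K:p_i\cdot Z\in E\}.
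\]
By \eqref{eq:remove}, each $p_i\cdot Z$ has the same distribution as
$\theta(p_1\cdots p_K)$. Hence
\[
\PP\bigl(\theta(p_1\cdots p_K)\in E\bigr)=\frac{\E I}{K+1}
\le\frac{K_0}{K+1}+\PP(I\ge K_0).
\]
It remains to show that $\PP(I\ge K_0)=o(1)$. Let $Z^*$ be obtained by rounding
each coordinate of $Z$ down to a multiple of $Q^{-3k}$. It takes at most
$Q^{3k^2}$ values.

\medskip
\noindent\textbf{Step 1: The point $Z^*$ is usually minor.}
Condition on $p_1,\dots,p_K$, and put $t=Lp_1\cdots p_K\le T$. If $Z^*$ is not
minor, then $\|sZ_d\|\le2Q^{1/4-d}$ for some $1\le s\le Q^{1/4}$. Thus there is a
real $y$ with
\begin{equation}\label{eq:major}
\chi_d\Bigl(\frac{s}{(tp_0)^d}\Bigr)=\frac y{p_0^d}\pmod 1,\qquad
|y|\le2Q^{1/4+d\eta}\le Q^{1/3}.
\end{equation}
Multiplying by $p_0^d$ gives $y=\chi_d(s/t^d)\pmod1$. So for each $s$, the number
$y$ belongs to a set of at most $3Q^{1/3}$ reals that does not depend on $p_0$.
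For each pair $(s,y)$, dispersion allows at most $Q^{1/4}$ primes $p_0$ in
\eqref{eq:major}. In total there are at most $3Q^{5/6}$ such primes, each of
probability at most $1/(QS(\cP))$. Since $S(\cP)\to\log(1+\eta)$,
\begin{equation}\label{eq:notminor}
\PP(Z^*\text{ is not minor})\ll_\eta Q^{-1/6}.
\end{equation}

\medskip
\noindent\textbf{Step 2: Summing over the minor values.}
Let $E^+$ be the union of the cubes of $E$ and all their neighbours. It is an
$R$-set of width at most $3^kQ^{-2\sigma}$. Since $p_i\le Q^2$, the coordinates of
$p_i\cdot Z$ and $p_i\cdot Z^*$ differ by at most $Q^{-k}\le1/R$. Therefore
$p_i\cdot Z\in E$ implies $p_i\cdot Z^*\in E^+$.

Fix a minor point $z$. Applying Lemma \ref{lem:orbit} on dyadic ranges, and using
$R^{-1}\le Q^{-2\sigma}$, we obtain
\[
\PP(p_i\cdot z\in E^+)\le\frac1{S(\cP)}
\sum_{\substack{Q<n\le Q^2\\ n\cdot z\in E^+}}\frac1n
\ll_{k,\eta}Q^{-2\sigma}\log Q .
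\]
For large $Q$ this probability is at most $Q^{-\sigma}$. For fixed $z$, these
events are independent as $i$ varies.

If $Z^*$ is minor and $I\ge K_0$, then there are a minor point $z$ among the
$Q^{3k^2}$ possible values, and a set of $K_0$ indices, such that
$p_i\cdot z\in E^+$ for all these indices. The union bound gives
\[
\PP(Z^*\text{ is minor and }I\ge K_0)\le Q^{3k^2}\,2^{K+1}Q^{-\sigma K_0}
\le2^{K+1}Q^{-k^2}.
\]
Together with \eqref{eq:notminor}, this proves the proposition.
\end{proof}

\section{Constructing a measure on divisors}\label{sec:measure}

Proposition \ref{prop:budget} concerns $K$ primes in one narrow range. Only a
small positive proportion of the integers have such a divisor. We compensate by
using a large but bounded number of ranges.

Fix $k\ge1$ and $0<\delta<1/10$. Choose an integer $B$ with
$\log B\ge6/\delta^2$, and put
\begin{equation}\label{eq:parameters}
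\sigma=\frac{\gamma\delta}{54B^2(k+1)},\quad
\tau=\frac{\sigma}{2k^2+2},\quad
K=\Bigl\lceil\frac{K_0}{\delta}\Bigr\rceil,\quad
\eta=\frac\tau K,\quad
\beta=\Bigl\lceil\frac2\tau\Bigr\rceil,
\end{equation}
where $K_0=\lceil4k^2/\sigma\rceil$. Then $\sigma\le\gamma/2$ and
$\eta\le1/(20k)$. A further integer $J=J(k,\delta)$ is chosen in Lemma
\ref{lem:cover}. For a large integer $\Lambda$ and $i\in[J]$, put
\[
Y=\Lambda^{6B^2},\qquad\kappa_i=\beta^i\Lambda,\qquad
R_i=Y^{(k+1)\kappa_i},\qquad Q_i=R_i^{1/\gamma}.
\]

Given a large real number $T$, let $\Lambda$ be the largest integer for which
$Q_J^{K+2}\le T$. Each $\log Q_i$ is a constant multiple of $\Lambda\log\Lambda$.
By the maximality of $\Lambda$, there is therefore $A_0=A_0(k,\delta)$ with
\begin{equation}\label{eq:A0}
T^{1/A_0}\le Q_1^{1/4}.
\end{equation}
In this section and the next, $T$ is sufficiently large in terms of $k$ and
$\delta$. The notation $o(1)$ refers to $T\to\infty$, equivalently
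$\Lambda\to\infty$, and is uniform in all data other than $k$ and $\delta$.

Let $\cU$, $\cV$, $\cL_i$ and $\cP_i$ be the sets of primes in
\[
(\Lambda^3,\Lambda^{3B}],\qquad(\Lambda^{3B},\Lambda^{3B^2}],\qquad
(Q_i^\tau,Q_i^{2\tau}],\qquad(Q_i,Q_i^{1+\eta}],
\]
respectively. These $2J+2$ sets are disjoint, since $Q_1^\tau>Y$ and
$Q_{i+1}^\tau\ge Q_i^2$. Choose $i$ uniformly from $[J]$. Then choose independent
random primes $u$ from $\cU$, $v$ from $\cV$, $\ell$ from $\cL_i$, and
$p_1,\dots,p_K$ from $\cP_i$. Let $\mu$ be the distribution of
\begin{equation}\label{eq:c}
c=uv\,\ell\,p_1\cdots p_K .
\end{equation}
Every $c$ in the support of $\mu$ satisfies
\begin{equation}\label{eq:support}
c\le YQ_J^{K+3\tau}\le T,\qquad
\sum_{p\mid c}\frac1p\le\frac{K+3}{\Lambda^3}\le\delta .
\end{equation}

\begin{lem}\label{lem:cover}
If $J$ is large enough in terms of $k$ and $\delta$, then for every interval $I$
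of at least $T^3$ positive integers and every function $F$ with $|F|\le1$,
\[
\Bigl|\sum_{n\in I}F(n)-\sum_cc\mu(c)\sum_{m:\,cm\in I}F(cm)\Bigr|\le2\delta|I|.
\]
\end{lem}

\begin{proof}
Put $w(n)=\sum_{c\mid n}c\mu(c)$, so that the double sum is
$\sum_{n\in I}w(n)F(n)$. Let $c'$ be an independent copy of $c$. Counting the
multiples of $c$ and of $\operatorname{lcm}(c,c')$ in $I$ gives
\[
\E_{n\in I}(w(n)-1)^2=\E\gcd(c,c')-1+O(T^2/|I|).
\]
By the Cauchy--Schwarz inequality, it is enough to prove
$\E\gcd(c,c')\le1+\delta^2$.

Two independent random primes $p,p'$ from a set $\cP$ satisfy
$\E\,p\one_{p=p'}=1/S(\cP)$. Hence $\E\gcd(u,u')$ and $\E\gcd(v,v')$ are at most
$1+\delta^2/5$.

Write $n=\ell p_1\cdots p_K$, and define $n'$ likewise. If the two scale indices
differ, then $\gcd(n,n')=1$. Suppose that both equal $i$. The greatest common
divisor of $p_1\cdots p_K$ and $p_1'\cdots p_K'$ is at most the sum, over all
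partial matchings $\mathcal M$ of $[K]$ with $[K]$, of
$\prod_{(j,j')\in\mathcal M}p_j\one_{p_j=p'_{j'}}$. There are at most $(K+1)^K$
matchings, and $S(\cP_i)\le1$. So the conditional expectation of $\gcd(n,n')$ is
at most
\[
\bigl(1+S(\cL_i)^{-1}\bigr)(K+1)^KS(\cP_i)^{-K}\le3\bigl(2(K+1)/\eta\bigr)^K .
\]
The scale indices agree with probability $1/J$. For large $J$ we therefore have
$\E\gcd(n,n')\le1+\delta^2/5$. By independence,
$\E\gcd(c,c')\le(1+\delta^2/5)^3\le1+\delta^2$.
\end{proof}

\section{Two small prime factors force cancellation}

We now estimate exponential sums over the divisors \eqref{eq:c}. The first lemma
shows that an average over $u$ and $v$ is small outside a very small set.

\begin{lem}\label{lem:deviation}
Let $U$ and $V$ be sets of $\kappa$ primes each, with $\max U<\min V$, and let
$L$ be the product of these $2\kappa$ primes. Let $d\ge1$ and
$|\zeta_{u,v}|\le1$, and put
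\[
G(t)=\E_{u\in U,\,v\in V}\,\zeta_{u,v}\,e\Bigl(\Bigl(\frac L{uv}\Bigr)^dt\Bigr).
\]
If $\kappa$ is large enough in terms of $\delta$, then
$\{t\in\T:|G(t)|\ge2\delta\}$ has measure at most $\kappa^{-\delta\kappa/2}$.
\end{lem}

\begin{proof}
Write $G=\E_{v\in V}G_v$, where $G_v$ is the average over $u$. Generate a uniform
point of $\T$ as
\[
t=t_0+\sum_{v\in V}\frac{j_v}{v^d},
\]
where $t_0\in\T$ and the $j_v\in\Z/v^d\Z$ are uniform and independent. Condition
on $t_0$. If $v'\in V$ and $v'\ne v$, then $v'$ divides $L/(uv)$. Thus $G_v(t)$
depends only on $j_v$, and the variables $G_v(t)$ are independent.

For distinct $u,u'\in U$ we have $0<|u^d-u'^d|<v^d$. Since $L/v$ is coprime to
$v$, the integers $(L/(uv))^d$, $u\in U$, are therefore distinct modulo $v^d$.
Orthogonality gives $\E|G_v(t)|^2\le1/\kappa$, and so
\[
\PP(|G_v(t)|\ge\delta)\le(\delta^2\kappa)^{-1}.
\]
If $|G(t)|\ge2\delta$, this event occurs for at least $\delta\kappa$ values of
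$v$. By independence, that has probability at most
$2^\kappa(\delta^2\kappa)^{-\delta\kappa}\le\kappa^{-\delta\kappa/2}$.
\end{proof}

The use of two primes matters here. Averaging over $u$ gains a power of $\kappa$
for each $v$. When all the primes are at most $\kappa^{O(1)}$, the exceptional
measure is consequently a fixed negative power of $L$.

For $x>0$, define
\[
\Xi(x)=\sup_{f,\phi}\Bigl|\sum_{c\le x}c\mu(c)f(c)e(\phi(c))\Bigr|,
\]
where $f$ runs over multiplicative functions with $|f|\le1$ and $\phi$ over
$(T,T^{1/A_0})$-admissible phases.

\begin{prop}\label{prop:main}
For $N\ge T^2$,
\[
\sum_{m\ge1}\Xi(N/m)\ll\delta N,
\]
with an absolute implied constant.
\end{prop}

\begin{proof}
For each $m$ choose $f_m$ and $\phi_m$ as in the definition of $\Xi$. We must
bound
\begin{equation}\label{eq:target}
\sum_m\bigl|\E\,c\,\one_{cm\le N}f_m(c)e(\phi_m(c))\bigr|,
\end{equation}
where $c$ is the random integer \eqref{eq:c}. Since $\sum_mc\one_{cm\le N}\le N$,
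an event of probability $\rho$ contributes at most $\rho N$. We condition on the
scale index $i$ and drop it from the notation.

\medskip
\noindent\textbf{Step 1: Grouping the small primes.}
Cut the ranges of $\cU$ and $\cV$ into $O_B(\Lambda\log\Lambda)$ intervals whose
endpoints have ratio at most $1+1/\Lambda$. Divide the primes in each interval
into groups of $\kappa$, leaving fewer than $\kappa$ over. As
$\kappa\le\beta^J\Lambda$, the leftover primes have reciprocal sum
$O_B(\kappa\Lambda^{-2}\log\Lambda)=o(1)$. Their contribution to
\eqref{eq:target} is $o(N)$.

We may therefore condition on $u\in U$ and $v\in V$, for groups $U\subset\cU$ and
$V\subset\cV$. Put
\[
b=(\max U)(\max V),\qquad N'=N/b,\qquad
\Pi=p_1\cdots p_K,\qquad n=\ell\,\Pi .
\]
We have $1-2/\Lambda\le uv/b\le1$. So for each choice of the primes, the
conditions $cm\le N$ and $nm\le N'$ differ for at most $2N/(\Lambda c)+1$ values
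of $m$. Replacing the first condition by the second costs at most
$2N/\Lambda+T=o(N)$.

The conditional probability of $(u,v)$ is $1/(uvS(U)S(V))$, and
$S(U)S(V)\ge\kappa^2/b$. Also $f_m(c)=f_m(uv)f_m(n)$. It thus suffices to prove
\begin{equation}\label{eq:target2}
\sum_m\E\,n\,\one_{nm\le N'}|G_m(n)|\ll\delta N',\qquad
G_m(n)=\E_{u\in U,\,v\in V}f_m(uv)e(\phi_m(uvn)).
\end{equation}
The terms with $|G_m(n)|<4\delta$ contribute at most $4\delta N'$.

\medskip
\noindent\textbf{Step 2: Large values lie in a thin set.}
Fix $m$, and write $\phi_m$ as in \eqref{eq:phase}, with $\chi_d$ dispersed.
Widths are taken in the $d$th direction. Let $L\le Y^\kappa$ be the product of
the primes in $U\cup V$, and define $\theta$ by \eqref{eq:theta}. Then
\[
\phi_m(uvn)=\sum_{j=1}^k\Bigl(\frac L{uv}\Bigr)^j\theta_j(n)+P(uvn).
\]
For each of the $Y^{k(k+1)}$ points $\alpha\in\T^k$ whose coordinates are
multiples of $Y^{-k-1}$, put
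\[
G^\alpha(z)=\E_{u\in U,\,v\in V}f_m(uv)\,
e\Bigl(\sum_{j=1}^k\alpha_j(uv)^j+\sum_{j=1}^k\Bigl(\frac L{uv}\Bigr)^jz_j\Bigr),
\qquad z\in\T^k .
\]
Regard $P(uvn)$ as a polynomial in $uv\le Y$, and round its nonconstant
coefficients to such a point $\alpha$. This gives
$|G_m(n)|\le|G^\alpha(\theta(n))|+2\pi k/Y$, and $2\pi k/Y\le\delta$.

Let $E$ be the union of the grid cubes of side $1/R$ that contain a point at
which some $|G^\alpha|$ is at least $3\delta$. We have shown that
\begin{equation}\label{eq:inE}
|G_m(n)|\ge4\delta\quad\Longrightarrow\quad\theta(n)\in E .
\end{equation}
On one cube, $G^\alpha$ varies by at most $2\pi kL^k/R\le2\pi k/Y\le\delta$.
Hence at every point of $E$ some $|G^\alpha|$ is at least $2\delta$. Once $\alpha$
and the coordinates $z_j$ with $j\ne d$ are fixed, $G^\alpha$ has the form treated
in Lemma \ref{lem:deviation}. Since $\kappa\ge\Lambda$, the width of $E$ is at
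most
\[
Y^{k(k+1)}\kappa^{-\delta\kappa/2}\le\Lambda^{-\delta\kappa/3}=Q^{-3\sigma},
\]
the equality being the definition of $\sigma$ in \eqref{eq:parameters}.

\medskip
\noindent\textbf{Step 3: Removing the prime $\ell$.}
Let $E'=\bigcup_{\ell\in\cL}\ell\cdot E$, which is again an $R$-set. Under
$z\mapsto\ell\cdot z$, a circle parallel to the $d$th axis has
$\prod_{j\ne d}\ell^j$ preimage circles, and each is stretched by the factor
$\ell^d$. So the width of $\ell\cdot E$ is at most $\ell^{k^2}Q^{-3\sigma}$, and
the width of $E'$ is at most
\[
Q^{2\tau(k^2+1)}Q^{-3\sigma}=Q^{-2\sigma}.
\]
By \eqref{eq:remove} and \eqref{eq:inE}, the inequality
$|G_m(\ell\Pi)|\ge4\delta$ implies $\theta(\Pi)\in E'$, a condition that does not
involve $\ell$.

We have $LQ^{K(1+\eta)}\le Q^{K+2}\le T$, and $\chi_d$ is
$(d,T,Q^{1/4})$-dispersed by \eqref{eq:A0}. Proposition \ref{prop:budget} gives
\begin{equation}\label{eq:rare}
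\PP(\theta(\Pi)\in E')\le\frac{K_0}{K+1}+o(1)\le2\delta .
\end{equation}

\medskip
\noindent\textbf{Step 4: Summing over $m$.}
By Chebyshev's bound and $S(\cL)\to\log2$, for every $x>0$ we have
\[
\E\,\ell\,\one_{\ell\le x}=\frac{\#\{\ell\in\cL:\ell\le x\}}{S(\cL)}
\ll\frac{x}{\tau\log Q},
\]
with an absolute constant. Take $x=N'/(m\Pi)$ and use \eqref{eq:rare}. This gives
\begin{equation}\label{eq:onem}
\E\,n\,\one_{nm\le N'}\one_{|G_m(n)|\ge4\delta}\ll\frac{\delta N'}{m\,\tau\log Q}.
\end{equation}
Finally, $Q^{K+\tau}<n\le Q^{K+3\tau}$. Thus the values $m>N'Q^{-K-\tau}$
contribute nothing to \eqref{eq:target2}, and the values $m<N'Q^{-K-4\tau}$
contribute at most $N'Q^{-\tau}$. Over the remaining values,
$\sum1/m\le1+3\tau\log Q$. Summing \eqref{eq:onem} proves \eqref{eq:target2}.
\end{proof}

\section{Completion of the proofs}

Let $N\ge T^3$, let $f$ be multiplicative with $|f|\le1$, and let $\phi$ be any
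phase. By \eqref{eq:support}, for each $c$ in the support of $\mu$ at most
$\delta N/c$ integers $m\le N/c$ have a common factor with $c$. For the others,
$f(cm)=f(c)f(m)$. Lemma \ref{lem:cover} therefore gives
\begin{equation}\label{eq:reduction}
\Bigl|\sum_{n\le N}f(n)e(\phi(n))\Bigr|\le4\delta N+
\sum_{m\le N}|f(m)|\Bigl|\sum_{c\le N/m}c\mu(c)f(c)e(\phi(cm))\Bigr| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:mod}]
(i) We may assume that $f(n)=0$ when $\gcd(n,q)>1$. Take $T=N^{1/3}$. If $c$ and
$m$ are coprime to $q$, then \eqref{eq:modchar} gives
\[
\frac{g(cm)}q=\sum_{j=1}^k\chi_{a_{-j}\bar m^j,\,q}(c^{-j})
+\sum_{j=0}^k\frac{a_jm^j}{q}\,c^j\pmod1 .
\]
Since $g$ is polar, Lemma \ref{lem:dispersed}(ii) shows that the right side is a
$(T,2(k+3)\log q)$-admissible phase in $c$. If $A$ is large in terms of $k$ and
$\delta$, then $T$ is sufficiently large and $2(k+3)\log q\le T^{1/A_0}$. By
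\eqref{eq:reduction} and Proposition \ref{prop:main}, the sum is $O(\delta N)$.
Take $\delta$ to be a small multiple of $\varepsilon$.

(ii) Let $\mathcal S$ be the set of $n\le N$ with no prime factor above
$y=\sqrt{\log q}$. Since $N\le y^{2A}$, Dickman's theorem gives
$|\mathcal S|\ge\rho N$ for some $\rho=\rho(A)>0$. Let $a_0$ be the least common
multiple of the numbers $n^k$ with $n\in\mathcal S$. For large $q$ we have
$a_0\le N^{ky}\le\sqrt q$. Put $\xi_n=a_0\bar n^k/q$. For $n\in\mathcal S$ we have
$a_0\bar n^k\equiv a_0/n^k\pmod q$, so $\|\xi_n\|\le q^{-1/2}$. With
$H=\lceil4/\rho\rceil$ and $q$ large, it follows that
\[
\frac\rho2\le\E_{n\in[N]}\bigl|\E_{h\in[H]}e(h\xi_n)\bigr|^2
\le\frac1H+\max_{1\le h<H}\bigl|\E_{n\in[N]}e(h\xi_n)\bigr| .
\]
The maximum is thus at least $\rho/4$. Each $a=ha_0$ here satisfies $0<a<q$, so it
is coprime to $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
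Take $T=\min(N^{1/3},W^{1/(2k+2)})$ and apply \eqref{eq:reduction}. Each inner sum
is at most $T$ in absolute value, so the values $m<N/T^2$ contribute at most
$N/T$. For $N/T^2\le m\le N$, the coefficient $x=x_d/m^d$ of $c^{-d}$ in
$\phi(cm)$ satisfies
\[
2T^{k+1}\le W\le|x|\le WT^{2k}\le W^2 .
\]
By Lemma \ref{lem:dispersed}(i), the phase $c\mapsto\phi(cm)$ is
$(T,6\log W)$-admissible. If $A$ is large in terms of $k$ and $\delta$, then $T$
is sufficiently large and $6\log W\le T^{1/A_0}$. Proposition \ref{prop:main}
again bounds the sum by $O(\delta N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gowers}]
(i) By monotonicity of the Gowers norms we may assume $r>k$. Put
$F(n)=e_q(g(n))$, choose $d$ with $a_{-d}\ne0$, and suppose that the conclusion
fails. Then $\|F(y+\cdot)\|_{U^r[H]}\ge\varepsilon/2$ for at least
$\varepsilon X/2$ values $y\in[X]$. Let $c_1$ and $\mathcal N$ be given by (G1)
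for $\varepsilon/2$.

Let $\delta\le c_1/8$ and an integer $H_0$ be chosen later in terms of
$k,r,\varepsilon$. Take $T=\min(H,q)^{1/3}$, with $A$ large in terms of all these
quantities, and let $\mu$ be the measure of Section \ref{sec:measure}. Put
\[
\Gamma(c,m)=\sup_{\psi\in\mathcal N}
\bigl|\E_{h\in[H_0]}F(c(m+h))\overline{\psi(h)}\bigr| .
\]
For each of the above $y$, (G1) and Lemma \ref{lem:cover} give
$\psi\in\mathcal N$ such that
\begin{align*}
c_1H&\le2\delta H+\sum_cc\mu(c)
\Bigl|\sum_{y<cm\le y+H}F(cm)\overline{\psi(cm)}\Bigr|\\
&\le2\delta H+2H_0T+\sum_cc\mu(c)\sum_{y<cm\le y+H}\Gamma(c,m).
\end{align*}
In the second line we replaced $m$ by $m+h$ and averaged over $h\in[H_0]$. The
first two terms there total at most $c_1H/2$. Each integer lies in at most $H$ of
the intervals $(y,y+H]$, so summing over $y$ gives
\[
\sum_cc\mu(c)\sum_{m\le2X/c}\Gamma(c,m)\ge\frac{\varepsilon c_1}4X .
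\]
The pairs $(c,m)$ have total weight at most $2X$. Hence
$\Gamma(c,m)\ge\varepsilon c_1/16$ on pairs of weight at least
$\varepsilon c_1X/8$. By (G2),
\begin{equation}\label{eq:lower}
\sum_cc\mu(c)\sum_{m\le2X/c}\bigl\|F(c(m+\cdot))\bigr\|_{U^r[H_0]}^{2^r}\ge c_2X,
\end{equation}
where $c_2>0$ depends only on $r$ and $\varepsilon$.

Now expand the norm. The tuples $(h_0,\dots,h_r)$ with $h_1\cdots h_r=0$
contribute $O_r(X/H_0)$. Fix any other tuple, and consider the rational functions
\[
\Delta_j(m)=\sum_{\omega\in\{0,1\}^r}(-1)^{|\omega|}(m+h_\omega)^{-j}
\]
over $\Z/q\Z$. The largest $h_\omega$ occurs only once, and $q>H_0$. So
$\Delta_d$ has a pole and is not identically zero. Discard the $O_{k,r}(1)$
residue classes of $m$ on which $\Delta_d(m)$ or some $m+h_\omega$ vanishes. They
contribute $O_{k,r}(X/q+T)$.

For the remaining $m$, and for $c\le T<q$, the polynomial part of $g$ cancels
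because $r>k$. We obtain
\[
\prod_\omega\mathcal C^{|\omega|}F(c(m+h_\omega))
=e_q\Bigl(\sum_{j=1}^ka_{-j}\Delta_j(m)\,\bar c^{\,j}\Bigr).
\]
By \eqref{eq:modchar} and Lemma \ref{lem:dispersed}(ii), this is $e(\phi(c))$ for
a $(T,T^{1/A_0})$-admissible phase $\phi$. The sum over $c$ is therefore at most
$\Xi(2X/m)$ in absolute value. Proposition \ref{prop:main} and \eqref{eq:lower}
now give
\[
c_2\ll_{k,r}\delta+\frac1{H_0}+\frac1q+\frac TX .
\]
This is false if we choose $\delta$ small, $H_0$ large, and then $A$ large.

(ii) We may assume $\varepsilon\le1/(r+1)$. Put $F_j(n)=e_q(g_j(n))$ and
$H=\lfloor\varepsilon\min(M,N)\rfloor$. Translating the rectangle shows that the
average in question equals
\[
\E_{m\in[M],\,n\in[N]}\ \E_{m',n'\in[H]}\prod_{j=0}^rF_j(m+jn+m'+jn')
+O(\varepsilon).
\]
Let $g_i$ be polar, let $\varepsilon'$ be given by (G3), and put $X=M+iN$. Then
$X\ge(r+1)H$, and each $y\in[X]$ equals $m+in$ for at most $(r+1)MN/X$ pairs
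$(m,n)$. Apply part (i) with order $r+1$, length $(r+1)H$ and error
$\varepsilon\varepsilon'/(r+1)$. For large $A$, Markov's inequality gives
\[
\|F_i(m+in+\cdot)\|_{U^{r+1}[(r+1)H]}\le\varepsilon'
\]
for all but $\varepsilon MN$ pairs $(m,n)$. For each pair with this property, the
inner average is at most $\varepsilon$ in absolute value by (G3). The whole
average is thus $O(\varepsilon)$, and rescaling $\varepsilon$ completes the proof.
\end{proof}

\end{document}
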